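\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title[Quantization of polynomial symplectomorphisms]{Quantization of polynomial symplectomorphisms over finite fields}
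\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we extend the Weil representation from the symplectic group to all polynomial symplectomorphisms of affine space. Over a finite field of sufficiently large characteristic, we attach to each polynomial contact transformation of bounded degree a unitary operator on $\C(\Fq^n)$, in a canonical and multiplicative way. Consequently, the quantization functor of Gurevich and Hadani extends to non-linear maps, and the representation space of a coadjoint orbit of a unipotent group depends only on the orbit as a pointed symplectic variety, not on the group. This answers, in large characteristic, a strong form of a question of Kazhdan. The main technical result attaches a canonical $\ell$-adic perverse sheaf to a family of polynomial contact transformations.
\end{abstract}

\maketitle

\section{Introduction}

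A procedure of quantization should produce a vector space from a symplectic manifold, naturally enough for the symplectomorphisms of the manifold to act on that space. Over a finite field, Gurevich and Hadani \cite{GH} achieved this for symplectic vector spaces and linear maps, and the resulting action is the Weil representation. They were guided by a question of Kazhdan: can one attach a canonical vector space to a coadjoint orbit of a unipotent group over a finite field? Such an orbit is again a symplectic affine space. However, it has no preferred linear structure, and two systems of Darboux coordinates on it differ by a polynomial map. To quantize the orbit itself, one must therefore quantize non-linear symplectomorphisms.

\subsection{Main results}

\subsubsection{The non-linear Weil representation}

Let $X=\A^n$, let $V=T^*X$, with coordinates $v=(x,\xi)$, and equip $C_n=V\times\A^1$ with the contact form $\alpha=dt-\xi\,dx$. Let $G_n$ be the group of polynomial automorphisms
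\[
g(v,t)=(\phi(v),\,t+\kappa(v))
\]
of $C_n$ which preserve $\alpha$. In characteristic zero, $G_n$ is a central extension, by the additive group, of the group of \emph{all} polynomial symplectomorphisms $\phi$ of $V$. By the degree of $g$ we mean the larger of the degrees of $g$ and $g^{-1}$. The elements of degree at most $d$ form a scheme $\mathbf G_{n,d}$ of finite type over $\Z[1/2]$.

The group $G_n$ contains $Sp(V)\ltimes H(V)$, where $H(V)$ is the Heisenberg group. It also contains the \emph{point transformations} $g_{\varphi,f}$, which lift the automorphisms $(x,t)\mapsto(\varphi(x),t+f(x))$. We write $\sigma$ for the Legendre character, and $\delta_y\in\C(\Fq^n)$ for the delta function at $y$.

\begin{theorem}[The non-linear Weil representation]\label{main}
For every $n$ and $d\geq2$ there is a bound $p_0(n,d)$ with the following property. Let $\Fq$ have characteristic $p>p_0(n,d)$, and let $\psi$ be a non-trivial additive character of $\Fq$. To each $g\in G_n(\Fq)$ of degree at most $d$ there is attached a unitary operator $\rho(g)$ on $\C(\Fq^n)$, such that:
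\begin{enumerate}
\item $\rho(gg')=\rho(g)\rho(g')$ whenever $g$, $g'$ and $gg'$ have degree at most $d$.
\item On $Sp(V)\ltimes H(V)$, $\rho$ is the Weil representation.
\item On point transformations,
\begin{equation}\label{point}
\rho(g_{\varphi,f})\,\delta_y=\sigma(\det d\varphi)\,\psi(f(y))\,\delta_{\varphi(y)}.
\end{equation}
\item The matrix entries lie in $\Q(\mu_p)$. They are given by
\[
\rho(g)(x,y)=\sum_{t\in\Fq}f^{\cK}(g,x,y,t)\,\psi(t),
\]
where $f^{\cK}$ is the trace function of an $\ell$-adic complex $\cK$ on $\mathbf G_{n,d}\times\A^{2n+1}$ over $\Z[1/2\ell]$, the same for all $q$ and $\psi$.
\end{enumerate}
\end{theorem}

The operators are canonical: a change of $d$, of $\ell$, or of any other auxiliary choice affects them in finitely many characteristics only. Letting $p$ vary, one obtains a homomorphism defined on the whole group,
\[
G_n(\Q)\longrightarrow \prod\nolimits_p U\big(\C(\mathbb F_p^n)\big)\Big/\bigoplus\nolimits_p U\big(\C(\mathbb F_p^n)\big).
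\]

The theorem also has an elementary consequence. A word in linear symplectic maps and point transformations defines, by (2) and (3), a matrix of exponential sums. If two words of bounded length and degree define the same contact transformation, then for large $p$ their exponential sums are equal.

\begin{remark}
A restriction on $p$ is necessary: (1)--(3) are contradictory when $d\geq p$. Let $g_a(v,t)=(v,t+ax_1^p)$, and let $w\in Sp(V)$ be the element which acts by Fourier transform. The elements $g_1$ and $wg_aw^{-1}$ commute. But $\rho(g_1)$ multiplies by a non-trivial additive character of $x_1$, while $\rho(wg_aw^{-1})$ runs through all translations of $x_1$ as $a$ varies. Our proof gives no explicit value for $p_0(n,d)$.
\end{remark}

\subsubsection{The canonical vector space of a coadjoint orbit}

Theorem \ref{main} extends the quantization functor of \cite{GH} to non-linear maps. We apply it to groups $U=\exp\mathfrak u$, where $\mathfrak u$ is a nilpotent Lie algebra over $\Fq$. Degrees of maps between orbits are measured in the charts of Subsection \ref{orbit_sub}.

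\begin{theorem}\label{orbit}
Fix $m$ and $d$, and let $p$ be large in terms of them. To each coadjoint orbit $\Omega$ of a group $U$ of dimension at most $m$, with a point $f\in\Omega(\Fq)$, there is attached a Hilbert space $\cH(\Omega,f)$, such that:
\begin{enumerate}
\item Every symplectic isomorphism $(\Omega,f)\to(\Omega',f')$ of degree at most $d$, between orbits of possibly different groups, induces a unitary isomorphism $\cH(\Omega,f)\to\cH(\Omega',f')$, compatibly with composition.
\item The action of $U(\Fq)$ on the prequantization of $\Omega$ induces an action on $\cH(\Omega,f)$. This is the irreducible representation which the orbit method assigns to $\Omega$.
\end{enumerate}
\end{theorem}

The base point cannot be dropped, since the translations of $V$ already act only projectively.

\subsubsection{Properties}

The functor of \cite{GH} is compatible with products, duality and symplectic reduction. We show that all three compatibilities persist for non-linear maps (Propositions \ref{product}--\ref{reduction}).

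\subsection{Earlier work}

Theorem \ref{orbit} should be compared with the work of Kamgarpour and Thomas \cite{KT}. For every finite $p$-group of class less than $p$, they construct compatible intertwiners between the models attached to oriented polarizations, and thus a canonical representation. Their space is built from subgroups of $U$, and so is natural for isomorphisms of groups. Ours requires a larger $p$, but is natural for isomorphisms of symplectic varieties.

For $n=1$, operators satisfying (1)--(3) can be obtained from the Jung--van der Kulk decomposition of $\operatorname{Aut}\A^2$. For $n\geq2$ we know of no usable generators and relations for $G_n$. To the best of our knowledge, Theorem \ref{main} is then new even for the subgroup generated by the elements in (2) and (3).

There is a parallel story for $\mathcal D$-modules. Belov-Kanel and Kontsevich \cite{BK} identified the tame symplectomorphisms with the tame automorphisms of the Weyl algebra. Dodd \cite{Do} attached an invertible bimodule to every polynomial symplectomorphism. Kontsevich \cite[Conjectures 5 and 6]{Ko} predicts that these bimodules are of motivic-exponential type, which suggests that they have $\ell$-adic counterparts. We construct such $\ell$-adic objects directly, and show that they are pure and independent of $\ell$. We do not prove that they are motivic.

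\subsection{The idea of the construction}

\subsubsection{Rigidity}

In \cite{GH,GH2} the kernel sheaf is the perverse extension of an explicit formula. For a non-linear map we have no formula, even on an open set. Instead we prescribe the \emph{microsupport} of the sheaf: for a family $\gamma$ of transformations, it should be the graph of $\gamma$. A sheaf with this microsupport is determined by its value at one member of the family, and multiplicativity follows.

\subsubsection{Existence}

Existence is proved over $\C$, by leaving algebraic geometry. We regard $\gamma$ as a real Hamiltonian isotopy, cut it off outside a large ball, and apply the theorem of Guillermou, Kashiwara and Schapira \cite{GKS}. Then we take an $\ell$-adic limit as the ball grows, and show that the limit is an algebraic sheaf.

\subsubsection{Return to finite fields}

Being unique, the sheaf descends to the field of definition of $\gamma$. It then spreads out over a finitely generated ring, and $\rho$ is given by its traces of Frobenius.

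Several of the ingredients are due to others. The microlocal use of the variable $t$ is Tamarkin's (see \cite{GS}). Sheaves on the $t$-line modulo constants are the standard model for exponential sums, going back to Katz \cite{K1} and to Kontsevich and Soibelman. That holomorphic Lagrangians give perverse sheaves was shown, in the Fukaya category, by Jin \cite{J}. The passage from rigidity to arithmetic follows Simpson \cite{Si}, Esnault and Groechenig \cite{EG}, and Petrov \cite{P}.

\subsection{Structure of the paper}

Section \ref{group_sec} collects elementary facts about $G_n$. In Section \ref{canonical_sec}, granting Theorem \ref{main}, we construct the quantization functor, apply it to coadjoint orbits, and state its properties. Section \ref{geom_sec} constructs the kernel sheaves (Theorem \ref{kernel}), and Section \ref{finite_sec} deduces Theorem \ref{main}. Statements which are not proved on the spot are proved in Appendix \ref{proofs_sec}.

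\section{Polynomial contact transformations}\label{group_sec}

\subsection{Basic elements}

The point transformation attached to $\varphi\in\operatorname{Aut}X$ and a polynomial $f$ is
\[
g_{\varphi,f}(x,\xi,t)=\big(\varphi(x),\ {}^t(d\varphi_x)^{-1}(\xi+df_x),\ t+f(x)\big).
\]
Those with $\varphi$ a translation and $f$ affine form the Heisenberg group $H(V)$, which acts simply transitively on $C_n$.

A linear symplectic map has a unique lift to $G_n$ with $\kappa$ a quadratic form. This embeds $Sp(V)$ in $G_n$. The image contains the \emph{shears} $g_{\mathrm{id},f}$ with $f$ quadratic, the elements $g_{A,0}$ with $A\in GL_n$, and the element
\[
w(x,\xi,t)=(-\xi,\,x,\,t-x\xi).
\]

\subsection{The Weil representation}

For odd $q>3$, let $W$ denote the Weil representation of $Sp(V)\ltimes H(V)$ on $\C(\Fq^n)$ \cite{Ge,GH}. On the point transformations in this group it is given by (\ref{point}). The operator $W(w)$ is a scalar multiple of the matrix $(\psi(xy))$.

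\subsection{Paths}

Let $k$ be a field of characteristic zero.

\begin{definition}
A \underline{path} over $k$ is an element $\gamma\in G_n(k[s])$ with $\gamma(0)=1$. Its end is $\gamma(1)$.
\end{definition}

\begin{lemma}\label{paths}
Over a $\Q$-algebra $R$, every $g\in G_n(R)$ is uniquely a product $hlu$, where $h\in H(V)$, $l\in Sp(V)$, and $u=(\phi,\kappa)$ fixes the origin of $C_n$ and has $d\phi_0=1$. The formula
\[
u_r(v,t)=\big(r^{-1}\phi(rv),\ t+r^{-2}\kappa(rv)\big)
\]
defines an element of $G_n(R[r])$ with $u_0=1$ and $u_1=u$. Every element of $G_n(k)$ is the end of a path.
\end{lemma}

Indeed, $h$ is determined by $g(0)$, and $l$ by the derivative of $h^{-1}g$. The form $d\kappa=\phi^*(\xi dx)-\xi dx$ vanishes to second order at the origin, so $\kappa$ vanishes to third order. The same applies to $u^{-1}$, and the claim about $u_r$ follows. Finally, $h$ and $l$ are products of elements of one-parameter unipotent subgroups.

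\section{Canonical vector space}\label{canonical_sec}

In this section $p$ is large in terms of the dimensions and degrees involved.

\subsection{The quantization functor}

\begin{definition}
Let $C$ be a variety over $\Fq$ with a $1$-form. An \underline{atlas} of degree $d$ is a non-empty set of isomorphisms $c:C\to(C_n,\alpha)$, called charts, whose transition maps $c'c^{-1}$ are elements of $G_n(\Fq)$ of degree at most $d$.
\end{definition}

Charts play the role which oriented Lagrangians play in \cite{GH}, and Theorem \ref{main}(1) plays the role of the strong Stone--von Neumann theorem. As there, we take horizontal sections:
\[
\cH(C)=\big\{(v_c)_c:\ v_c\in\C(\Fq^n),\ \ v_{c'}=\rho(c'c^{-1})\,v_c\big\}.
\]
Each chart identifies $\cH(C)$ with $\C(\Fq^n)$, and the resulting inner product is independent of the chart.

Let $F:C\to C'$ be an isomorphism such that all the maps $c'Fc^{-1}$ lie in $G_n(\Fq)$ and have degree at most $d$. The operators $\rho(c'Fc^{-1})$ define a single unitary map $\cH(F):\cH(C)\to\cH(C')$. We have $\cH(F'F)=\cH(F')\cH(F)$ whenever the three terms are defined. In particular, $\cH$ is a functor on the groupoid of varieties with an atlas of degree $d$.

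\subsection{Coadjoint orbits}\label{orbit_sub}

Let $U=\exp\mathfrak u$ have dimension at most $m<p$. Let $f\in\mathfrak u^*$ have stabilizer $U_f$ and orbit $\Omega$, of dimension $2n$. Put $\chi=f\circ\log$. The \emph{prequantization} of $\Omega$ is the quotient $C_f$ of $U\times\A^1$ by the relation $(u,t)\sim(uh,t-\chi(h))$, $h\in U_f$, with the form $dt+f(u^{-1}du)$. It is an $\A^1$-torsor over $\Omega$, with an action of $U$ and a base point $[1,0]$.

Choose a polarization $P=\exp\mathfrak p$ of $f$. A Malcev basis through $\mathfrak p$ gives a map $s:X\to U$ such that $(x,h)\mapsto s(x)h$ is an isomorphism $X\times P\to U$. Define
\begin{equation}\label{chart}
c\,[s(x)h,t]=(x,\xi,t+\chi(h)),\qquad \xi\,dx=-(\operatorname{Ad}^*_hf)(s^{-1}ds).
\end{equation}

\begin{proposition}\label{atlas}
The maps (\ref{chart}), composed with the elements of $U(\Fq)$, form an atlas on $C_f$ whose degree is bounded in terms of $m$. The representation of $U(\Fq)$ on $\cH(C_f)$ is isomorphic to $\operatorname{Ind}_{P(\Fq)}^{U(\Fq)}\psi\circ\chi$.
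\end{proposition}

Theorem \ref{orbit} follows, with $\cH(\Omega,f)=\cH(C_f)$. Indeed, let $\phi$ be a symplectomorphism of $V$ of degree at most $d$. For $p>2d$, the closed form $\phi^*(\xi dx)-\xi dx$ has a primitive of degree at most $2d$, which is unique up to a constant among polynomials of degree less than $p$. So a pointed symplectic isomorphism of bounded degree has a unique pointed lift $C_f\to C_{f'}$ of bounded degree. By uniqueness, these lifts are compatible with composition.

\subsection{Properties of the quantization functor}

We state the properties in charts.

\subsubsection{Products}
For $g\in G_n$ and $g'\in G_{n'}$ put
\[
(g\times g')(v,v',t)=(\phi(v),\,\phi'(v'),\,t+\kappa(v)+\kappa'(v')).
\]

\begin{proposition}\label{product}
We have $\rho(g\times g')=\rho(g)\otimes\rho(g')$.
\end{proposition}

\subsubsection{Duality}
Let $\overline g$ be the conjugate of $g$ by $(x,\xi,t)\mapsto(x,-\xi,-t)$.

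\begin{proposition}\label{duality}
The matrix $\rho(\overline g)$ is the complex conjugate of $\rho(g)$. Hence the two operators are contragredient.
\end{proposition}

\subsubsection{Reduction}
Write $x=(x',x'')\in\A^{n'}\times\A^{n''}$. Let $N=\{x'=0\}\subset C_n$, and let $pr:N\to C_{n''}$ forget $\xi'$.

\begin{proposition}\label{reduction}
Suppose that $g(N)=N$ and $pr\circ g=g''\circ pr$, with $g''\in G_{n''}(\Fq)$. Let $j(g)\in\Fq^\times$ be the determinant of $g$ on the normal bundle of $N$. Then
\[
\rho(g)(\delta_0\otimes v)=\sigma(j(g))\,\delta_0\otimes\rho(g'')v,\qquad v\in\C(\Fq^{n''}).
\]
\end{proposition}

Taking $n''=0$, we see that the vector $\rho(g)\delta_0$ depends only on the Legendrian subvariety $g\{x=0,t=0\}$ and on the volume form it inherits. This is the curved version of the vector which \cite{GH} attaches to an oriented Lagrangian subspace.

\section{Geometric kernels}\label{geom_sec}

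\subsection{Preliminaries from microlocal sheaf theory}

A complex of sheaves $F$ on a real manifold $M$ has a microsupport $SS(F)\subset T^*M$ \cite{KS}. All functors are derived. Complexes may be unbounded; for the theory in this generality see \cite{RS,Gu}. We use the following facts.

\begin{enumerate}
\item[(M1)] The microsupport of a cone lies in the union of those of its terms, and $SS(F\boxtimes F')\subset SS(F)\times SS(F')$. For a closed embedding $i$, $SS(i_*F)$ is the full preimage of $SS(F)$. If $E$ is contractible, a complex on $M\times E$ is pulled back from $M$ exactly when its microsupport has zero component along $E$ \cite[\S\S5.1, 5.4]{KS}.

\item[(M2)] Let $f:E'\to E$ be an affine map of real vector spaces. If $(e',\mu')\in SS(f^*F)$, there are $(e_j,\mu_j)\in SS(F)$ with $e_j\to f(e')$ and $f^*\mu_j\to\mu'$. If $(e,\mu)\in SS(f_!F')$, there are $(e'_j,\mu'_j)\in SS(F')$ with $f(e'_j)\to e$ and $\mu'_j\to f^*\mu$ \cite[Theorems 1.12, 1.16]{GS}.

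\item[(M3)] The microsupports of $\bigoplus F_j$ and $\prod F_j$ lie in the closure of $\bigcup SS(F_j)$ \cite[Exercise V.7]{KS}, \cite[Proposition 3.4]{GV}.

\item[(M4)] Where $SS(F)$ is contained in a conic Lagrangian submanifold $\Lambda$, the complex $F$ has a \emph{type}. This is a complex of modules, exact in $F$, and locally constant on $\Lambda$ up to shift. If $\Lambda=T^*_NM$, then at each point of $\Lambda$, $F$ is microlocally isomorphic to a constant complex on $N$, whose stalk is the type up to shift \cite[Proposition 6.6.1, \S7.5]{KS}.

\item[(M5)] Let $h_r$, $r\in\R$, be a smooth Hamiltonian on $T^*M\setminus0$, homogeneous of degree one, with complete flow $\Theta_r$. The \emph{movie} of a subset $\Lambda$ is the set of covectors $\Theta_r(\lambda)-h_r(\Theta_r\lambda)\,dr$ on $\R\times M$, with $\lambda\in\Lambda$. Every sheaf $F_0$ on $\{0\}\times M$ extends to a complex on $\R\times M$ whose microsupport, off the zero section, lies in the movie of $SS(F_0)\setminus0$ \cite[Theorem 3.7, Proposition 3.12]{GKS}.

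\item[(M6)] The microsupport of an algebraically constructible complex on a smooth complex variety is an algebraic Lagrangian, and the types at its general points are perfect. With field coefficients, it is the union of the microsupports of the simple perverse constituents, and the total dimension of such a type is the sum of those of the constituents \cite[\S\S8.5, 10.3]{KS}. By Kashiwara's index formula, the characteristic cycle and the \emph{rank function} (the Euler characteristic of the stalks) determine each other through the local Euler obstruction. The latter is algebraic \cite{Go}, so the microsupport of an $\ell$-adic complex commutes with automorphisms of $\C$.
\end{enumerate}

\subsection{Sheaves modulo constants}

Let $\pi:M\times\C\to M$ be the projection. We write the $\C$-component of a covector as $\re(\tau\,dt)$, and put
\[
ss(F)=SS(F)\cap\{\tau\neq0\}.
\]
We call $F$ \emph{negligible} if $ss(F)=\emptyset$, that is, if $F$ is pulled back from $M$.

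Let $F^\circ$ be the convolution in $t$, with compact supports, of $F$ with $j_*\Z(1)[1]$, where $j:\C^\times\to\C$. There is a triangle $\pi^*\pi_!F(1)[1]\to F^\circ\to F$, and $\pi_!F^\circ=0$. The functor $F\mapsto F^\circ$ kills negligible complexes and commutes with restriction in $M$. We write $F\approx F'$ if $F^\circ\simeq F'^\circ$. The same notation applies to $\ell$-adic complexes.

The next lemma says that $F^\circ$ is controlled by $ss(F)$.

\begin{lemma}\label{local}
Let $\Sigma\subset\C$ be finite, and suppose that $ss(F)$ lies in the conormal bundle of $M\times\Sigma$. Then $F^\circ$ is locally constant on $M\times\Sigma$ and on its complement. If the types of $F$ along $ss(F)$ are perfect, so are the stalks of $F^\circ$.
\end{lemma}

It has two consequences.

\begin{lemma}[Rigidity]\label{rigid}
Let $E$ be a linear subspace of a real vector space $M$. If $ss(F)$ lies in the conormal bundle of $E\times\{0\}$, then $F^\circ$ is supported on $E\times\C$, and there it is pulled back from $\C$.
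\end{lemma}

Indeed, $F$ is negligible over $M\setminus E$, so $F^\circ$ vanishes there. On $E\times\C$, apply Lemma \ref{local} and (M1).

\begin{proposition}[Algebraicity]\label{algebraic}
Let $Y$ be a smooth complex variety, and $F$ a complex of sheaves of $\Z_\ell$-modules on $Y\times\C$. Assume:
\begin{enumerate}
\item[$(*)$] $ss(F)$ lies in a closed conic isotropic algebraic subvariety of $T^*(Y\times\C)$, and $F$ has perfect type at the general point of each of its Lagrangian components which meets $\{\tau\neq0\}$.
\end{enumerate}
Then $F^\circ$ is bounded and algebraically constructible.
\end{proposition}

\subsection{Kernels and their Lagrangians}

Let $S$ be a vector space of parameters. A \emph{kernel} over $S$ is a complex on $S\times X\times X\times\A^1$. Kernels are composed by the rule
\[
(K\ast K')(s,x,z,t)=\int_{y,\,t'}K(s,x,y,t-t')\otimes K'(s,y,z,t'),
\]
where the integral has compact supports. The unit $\cI$ is the constant sheaf on $\{x=y,\ t=0\}$. Negligible kernels form an ideal.

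Let $\gamma:S\to G_n(\C)$ be a family of bounded degree, whose coefficients are smooth functions on the real vector space $S$. The pull-back of $\alpha$ under the action map $S\times C_n\to C_n$ is $\alpha+\beta_\gamma$, where $\beta_\gamma(s,v)$ is a complex valued covector on $S$. We have
\begin{equation}\label{cocycle}
\beta_{\gamma\gamma'}(s,v)=\beta_\gamma(s,\phi'_s(v))+\beta_{\gamma'}(s,v).
\end{equation}

\begin{definition}
The \underline{Lagrangian of the family} $\gamma$ is the set $\Lambda_\gamma$ of covectors
\[
\re\tau\big(dt-\xi\,dx+\eta\,dy-\beta_\gamma(s,y,\eta)\big)
\]
at the points $(s,x,y,t)$, where $\tau\neq0$ and $(x,\xi,t)=\gamma(s)(y,\eta,0)$.
\end{definition}

This is a connected conic Lagrangian submanifold, closed in $\{\tau\neq0\}$. Both $(s,y,\eta,\tau)$ and $(s,x,\xi,\tau)$ are global coordinates on it. For the constant family $1$, we have $\Lambda_1=ss(\cI)$.

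\begin{lemma}\label{estimate}
Suppose that $ss(K)\subset\Lambda_\gamma$ and $ss(K')\subset\Lambda_{\gamma'}$. Then $ss(K\ast K')\subset\Lambda_{\gamma\gamma'}$. For an affine map $f:S'\to S$, we have $ss(f^*K)\subset\Lambda_{\gamma\circ f}$.
\end{lemma}

\subsection{Existence over the complex numbers}

\begin{proposition}\label{existence}
Let $S=\C^m$, and let $\gamma\in G_n(\C[S])$ satisfy $\gamma(0)=1$. For every prime $\ell$ there is an algebraically constructible $\Z_\ell$-kernel $K$ with $ss(K)=\Lambda_\gamma$, of type $\Z_\ell$ up to shift, such that $K|_{s=0}\approx\cI$.
\end{proposition}

The proof has four steps. Put $M=S\times X\times X\times\C$.

\textbf{Step 1. An isotopy.} Choose a smooth function $\theta:\R\to[0,1]$, equal to $0$ for $r\leq1/3$ and to $1$ for $r\geq2/3$. Consider the family $\Gamma(r,s)=\gamma(\theta(r)s)$, and write $\beta_\Gamma=b\,ds+H\,dr$. Write the covectors of $M$ with $\tau\neq0$ as
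\[
\re\tau(dt-\xi\,dx+\eta\,dy-\mu\,ds),
\]
and put $z=(s,\mu,x,\xi,y,\eta)$. Let $\Theta_r$ be the map which fixes $s,y,\eta,\tau$, adds $b(r,s,x,\xi)$ to $\mu$, and applies $\Gamma(r,s)$ to $(x,\xi,t)$.

Pull-back by $\Theta$ adds $\re(\tau H)\,dr$ to the Liouville form. So $\Theta_r$ is a homogeneous Hamiltonian isotopy of $\{\tau\neq0\}$, with Hamiltonian $h_r=\re(\tau H)\circ\Theta_r^{-1}$. This function does not depend on $t$, and vanishes for $r\notin[1/3,2/3]$. The movie of $\Lambda_1$ is $\Lambda_\Gamma$.

\textbf{Step 2. Cutting off.} Let $\chi_j(z)$ be a smooth compactly supported function, equal to $1$ for $|z|\leq j$. Near a non-zero covector with $\tau=0$, $|z|$ is large. Hence $\chi_jh_r$ extends by zero to a smooth homogeneous function on $T^*M\setminus0$. Its flow is complete, since it preserves $\tau$, commutes with translations of $t$, and has compact support in $z$.

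Apply (M5) to $\cI$, with coefficients in $\Z$. We get complexes $F_j$ on $\R\times M$. Over $r<1/3$ and over $r>2/3$, $SS(F_j)$ has zero $dr$-component. In particular, over $r<1/3$, $F_j$ is the pull-back of $\cI$.

Let $Q$ be a compact set of covectors on $\R\times M$ with $\tau\neq0$. The trajectories of $\Theta$ which lead from $Q$ back to $r=0$ stay in a compact set. For large $j$ they are therefore also trajectories of the cut-off flow. Hence
\begin{equation}\label{compact}
SS(F_j)\cap Q\subset\Lambda_\Gamma\qquad\text{for all large }j.
\end{equation}

\textbf{Step 3. The limit.} The product $\prod_jF_j$ is a complex of modules over the ring $R=\prod_j\Z$. Since $\Z_\ell$ is compact, the limit along a non-principal ultrafilter defines a ring homomorphism $R\to\Z_\ell$. Put
\[
F=\Big(\prod\nolimits_jF_j\Big)\otimes_R\Z_\ell.
\]
Omitting finitely many factors does not change $F$. Using a free resolution of $\Z_\ell$, we see that for any $j_0$, $F$ is built from $\prod_{j\geq j_0}F_j$ by sums, shifts and cones. By (M3) and (\ref{compact}),
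\[
ss(F)\subset\Lambda_\Gamma.
\]
By (M3) again, over $r>2/3$, $F$ is the pull-back of $F|_{r=1}$.

Over $r<1/3$, a computation on convex open sets shows that $\prod_jF_j$ is the constant sheaf $R$ on the support of $\cI$. So there $F$ is $\cI$, with coefficients in $\Z_\ell$. Since $\Lambda_\Gamma$ is connected, (M4) shows that $F$ has type $\Z_\ell$, up to shift, along all of $\Lambda_\Gamma$.

\textbf{Step 4. Return to algebraic geometry.} Put $K=(F|_{r=1})^\circ$. By Step 3, $ss(K)=\Lambda_\gamma$, and $K$ has type $\Z_\ell$ up to shift. Since $\Lambda_\gamma$ is algebraic, $K$ is algebraically constructible by Proposition \ref{algebraic}.

Finally, $\Gamma(r,0)=1$ for all $r$. By Lemma \ref{estimate}, $ss(F|_{s=0})\subset\Lambda_1$. By Lemma \ref{rigid}, $(F|_{s=0})^\circ$ is independent of $r$. Comparing $r=1$ with $r=0$ gives $K|_{s=0}\approx\cI$. The proposition is proved.

\subsection{The canonical kernels}

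Let $k$ be $\C$, or a finitely generated field of characteristic zero, and let $S=\A^m_k$. From now on, kernels are bounded constructible $\Q_\ell$-complexes over $k$. Let $A(S)$ be their Grothendieck group, modulo the classes of negligible kernels. It is a ring under $\ast$. As a group, it is free on the non-negligible simple perverse sheaves, since subquotients of negligible perverse sheaves are negligible \cite[4.2.6]{BBD}.

For $\gamma\in G_n(k[S])$, let $A_\gamma\subset A(S)$ be spanned by the kernels with $ss\subset\Lambda_\gamma$. This condition is tested after embedding $k$ in $\C$, and by (M6) the embedding does not matter. Lemma \ref{estimate} gives $A_\gamma A_{\gamma'}\subset A_{\gamma\gamma'}$. Lemma \ref{rigid} gives:
\begin{equation}\label{constant}
\text{every element of }A_1\text{ is constant along }S.
\end{equation}
This holds over $k$ itself. Indeed, being pulled back along a projection $e$ with affine space fibers means that $e^*e_*F\to F$ is invertible, and this can be checked over $\C$.

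Below, geometric irreducibility is understood with coefficients in $\overline\Q_\ell$.

\begin{theorem}[Canonical kernels]\label{kernel}
Suppose that $\gamma(0)=1$. There is a geometrically irreducible shifted perverse sheaf $\cK_\gamma$ over $k$, unique up to isomorphism, with
\[
ss(\cK_\gamma)=\Lambda_\gamma\qquad\text{and}\qquad\cK_\gamma|_{s=0}\approx\cI.
\]
Its type is one-dimensional. Its class $a_\gamma$ is the only element of $A_\gamma$ which equals $1$ at $s=0$. In particular,
\[
a_{\gamma\gamma'}=a_\gamma\,a_{\gamma'}.
\]
\end{theorem}

\section{Passage to finite fields}\label{finite_sec}

\subsection{Models}

Let $k$ be finitely generated over $\Q$. The letter $B$ denotes a finitely generated $\Z[1/2\ell]$-subalgebra of $k$ with fraction field $k$. To \emph{shrink} $B$ is to invert a non-zero element.

\begin{proposition}\label{model}
The kernel $\cK_\gamma$ and its Verdier dual extend over some $B$, in such a way that:
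\begin{enumerate}
\item[(a)] For every homomorphism of $B$ to a finitely generated field of characteristic zero, the fiber of $\cK_\gamma$ has class $a_{\gamma'}$, where $\gamma'$ is the image of $\gamma$.
\item[(b)] For every homomorphism of $B$ to a finite field, the two fibers are mutually dual, geometrically irreducible, shifted perverse sheaves.
\end{enumerate}
\end{proposition}

\subsection{From kernels to operators}

Fix $\iota:\overline\Q_\ell\simeq\C$. Given a kernel $K$ over $B$, a homomorphism $b:B\to\Fq$, a point $s\in S(\Fq)$ and a character $\psi$, form the matrix
\[
\Op_{b,s}(K)(x,y)=\sum_{t\in\Fq}f^K(b,s,x,y,t)\,\psi(t).
\]
By the trace formula, $\Op$ turns $\ast$ into the matrix product.

\begin{lemma}\label{special}
Suppose that two kernels over $B$ have the same class in $A(S)$. After shrinking $B$, their fibers have the same class at every point of $\Spec B$, and their matrices $\Op_{b,s}$ coincide.
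\end{lemma}

Consider the functions which assign to each triple $(\Fq,\psi,b:B\to\Fq)$ an operator on $\C(\Fq^n)$. Let $\mathfrak F(k)$ be the ring of \emph{germs} of such functions, that is, the direct limit over $B$. For a path $\gamma$, let $\rho(\gamma)\in\mathfrak F(k)$ be the germ of $\Op_{b,1}(\cK_\gamma)$. By Theorem \ref{kernel} and Lemma \ref{special}, this germ is well defined, multiplicative in $\gamma$, and compatible with extensions of $k$.

\begin{proposition}\label{ends}
The germ $\rho(\gamma)$ depends only on the end of $\gamma$. The resulting homomorphism
\[
\rho:G_n(k)\longrightarrow\mathfrak F(k)^\times
\]
agrees with $W$ on $Sp(V)\ltimes H(V)$, and satisfies (\ref{point}).
\end{proposition}

\begin{proposition}\label{unitary}
Each germ $\rho(g)$ is unitary.
\end{proposition}

\begin{proposition}\label{independent}
The germ $\rho(g)$ does not depend on $\ell$ or $\iota$. It has a representative which satisfies $\nu(\rho_\psi(g))=\rho_{\nu\circ\psi}(g)$ for all automorphisms $\nu$ of $\C$. In particular, its entries lie in $\Q(\mu_p)$.
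\end{proposition}

\subsection{Proof of Theorem \ref{main}}\label{uniform}

We first build the complex $\cK$, by Noetherian induction. Let $T$ be a reduced closed subscheme of $\mathbf G_{n,d}[1/\ell]$ with a generic point of characteristic zero, and let $k$ be the residue field of that point. The tautological element of $G_n(k)$ is the end of a path $\gamma$. Choose $B$ as in Proposition \ref{model}, with $\Spec B$ open in $T$. Over $\Spec B$ take the kernel $\cK_\gamma|_{s=1}$, and continue with the complement.

After finitely many steps, what remains lies over finitely many primes. Let $\cK$ be the direct sum of the extensions by zero of the chosen kernels. Define $\rho$ by the formula in part (4) of the theorem. By Proposition \ref{model}(a) and Lemma \ref{special}, the germ of this function at \emph{every} point $g\in\mathbf G_{n,d}(k)$ of characteristic zero is the germ $\rho(g)$ of Proposition \ref{ends}.

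The same induction proves the following principle. Consider a property of pairs $(b,\psi)$, where $b$ is a finite field point of a scheme $T$ of finite type over $\Z$. Suppose that for each point of $T$ of characteristic zero, the property holds on a dense open subset of its closure. Then it holds everywhere for large $p$.

For (1), apply the principle to the scheme of pairs $(g,g')$ such that $g$, $g'$ and $gg'$ have degree at most $d$, using Proposition \ref{ends}. For (2) and (3), apply it to $Sp(V)\ltimes H(V)$ and to the scheme of point transformations of degree at most $d$. Applied to $\mathbf G_{n,d}$, with Propositions \ref{unitary} and \ref{independent}, it gives unitarity, rationality, and independence of the choices. The theorem is proved.

\appendix

\section{Proofs of statements}\label{proofs_sec}

\subsection{Proof of Lemma \ref{local}}

We may assume that $F=F^\circ$, so that $\pi_!F=0$. For every contractible open set $D\subset\C\setminus\Sigma$, the complex $F|_{M\times D}$ is pulled back from $M$, by (M1).

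After a rotation, the closed rays $r_a=a+\R_{\leq0}$, $a\in\Sigma$, are disjoint. Their complement $D$ is homeomorphic to a disc. Write $F|_{M\times D}=\pi^*N$. Similarly, write $F=\pi^*N_a$ over a thin open half-strip in $\{\re(t-a)<0\}$ around $r_a\setminus\{a\}$. Put
\[
\Phi_a=\big(\Gamma_{\{\re(t-a)\geq0\}}F\big)\big|_{M\times\{a\}}.
\]

Restrict the triangle of local cohomology to $M\times r_a$. It becomes
\begin{equation}\label{ray}
\Phi_a\longrightarrow F|_{M\times r_a}\longrightarrow\pi^*N_a,
\end{equation}
with the first term placed at $t=a$. A closed ray has no compactly supported cohomology, so $\pi_!(F|_{M\times r_a})=\Phi_a$. The decomposition of $\C$ into $D$ and the rays now gives a triangle $N[-2]\to\pi_!F\to\bigoplus_a\Phi_a$. Hence
\[
N\simeq\bigoplus\nolimits_a\Phi_a[1].
\]

By the definition of microsupport, the germ of $\Phi_a$ at $e\in M$ depends only on the microlocal class of $F$ at the covector $\re dt$ over $(e,a)$. By (M4), $\Phi_a$ is locally constant, and its stalk is the type of $F$ up to shift. So $N$ is locally constant. Then so is each $N_a$, which is isomorphic to $N$ because the half-strip meets $D$. Restricting (\ref{ray}) to $t=a$ shows the same for $F|_{M\times\{a\}}$. The same formulas give the claim about perfect stalks.

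\subsection{Proof of Proposition \ref{algebraic}}

Condition $(*)$ is stable under cones, and holds for algebraically constructible complexes by (M6). Assume that $F=F^\circ$. We argue by Noetherian induction on a closed subvariety $Z\subset Y$ such that $F$ is supported on $Z\times\C$.

Let $U\subset Z$ be a non-empty, smooth, irreducible open subset, and put $F'=F|_{U\times\C}$. Let $A$ be the isotropic variety in $(*)$. Let $A'$ be the set of covectors on $U\times\C$ all of whose extensions to $Y\times\C$ lie in $A$. By (M1), $F'$ satisfies $(*)$ with respect to $A'$.

Each component of $A'$ lies in the conormal variety of its projection to $U\times\C$. If the component meets $\{\tau\neq0\}$, this projection is not dense. After shrinking $U$, the union $\Sigma$ of these projections is finite and \'etale over $U$. Then $ss(F')$ lies in the conormal bundle of $\Sigma$, and the types there are perfect by (M4).

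Locally on $U(\C)$, a diffeomorphism over $U$ carries $\Sigma$ to a constant finite set. It preserves both the locus $\tau=0$ and the vanishing of $\pi_!$. By Lemma \ref{local}, $F'$ is locally constant, with perfect stalks, on $\Sigma$ and on its complement. So its extension by zero is algebraically constructible.

The cone of the map from this extension to $F$ is the restriction of $F$ to $(Z\setminus U)\times\C$. It satisfies $(*)$ and has $\pi_!=0$, so the induction hypothesis applies to it.

\subsection{Proof of Lemma \ref{estimate}}

The kernel $K\ast K'$ is obtained from $K\boxtimes K'$ by a linear pull-back and a linear push-forward. Take a covector
\[
\mu+\re\tau(dt-\xi\,dx+\zeta\,dz)\in ss(K\ast K')
\]
at $(s,x,z,t)$, where $\mu$ is a covector on $S$. By (M1) and (M2), there are covectors $\lambda_j\in SS(K)$ at $(s_j,x_j,y_j,t_j)$ and $\lambda'_j\in SS(K')$ at $(s'_j,y'_j,z_j,t'_j)$, such that
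\[
s_j,s'_j\to s,\quad x_j\to x,\quad z_j\to z,\quad y_j-y'_j\to0,\quad t_j+t'_j\to t,\quad \tau_j,\tau'_j\to\tau.
\]
Moreover, their $x$- and $z$-components tend to the given ones, the sum of their $y$-components tends to $0$, and the sum of their $S$-components tends to $\mu$.

Since $\tau\neq0$, eventually $\lambda_j\in\Lambda_\gamma$ and $\lambda'_j\in\Lambda_{\gamma'}$. The global coordinates $(s,x,\xi,\tau)$ of $\lambda_j$ converge, and so do the global coordinates $(s,z,\zeta,\tau)$ of $\lambda'_j$. Hence both sequences converge, in $\Lambda_\gamma$ and $\Lambda_{\gamma'}$, and the limits have the same $(y,\eta)$. By (\ref{cocycle}), the given covector lies in $\Lambda_{\gamma\gamma'}$.

For $f^*K$ the argument is the same: the sequence provided by (M2) has convergent coordinates $(s,y,\eta,\tau)$, so it converges in $\Lambda_\gamma$.

\subsection{Proof of Theorem \ref{kernel}}\label{kernel_proof}

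\textbf{Step 1. The case $k=\C$.} The kernel $K$ of Proposition \ref{existence} is an $\ell$-adic complex \cite[6.1.2]{BBD}. Its type is one-dimensional, and $\Lambda_\gamma$ is irreducible. By (M6), exactly one simple perverse constituent $P$ of $K\otimes\Q_\ell$ is not negligible. It remains simple over $\overline\Q_\ell$, since its summands there are conjugate and so have the same microsupport. Thus $K\otimes\Q_\ell\approx P[i]$ for some $i$, and we put $\cK_\gamma=P[i]$.

\textbf{Step 2. Uniqueness.} This step applies over any $k$ for which existence is known. By (\ref{constant}), $a_\gamma a_{\gamma^{-1}}=1$. If $a\in A_\gamma$ equals $1$ at the origin, then likewise $a_{\gamma^{-1}}a=1$. Hence $a=a_\gamma$. The class $a_\gamma$ determines $P$, and the restriction to $s=0$ determines $i$.

\textbf{Step 3. Descent to a finite extension.} Let $k\subset\C$ be finitely generated. By (M6) and uniqueness, the isomorphism class of $P$ is invariant under $\operatorname{Aut}(\C/k)$. So $P$ is the perverse extension of an absolutely irreducible local system $\cL$ on $Z_{\overline k}$, where $Z$ is smooth and geometrically connected over $k$. The class of $\cL$ is Galois invariant.

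Choose a finite extension $k'$ with $Z(k')\neq\emptyset$, so that
\[
\pi_1(Z_{k'})=\pi_1(Z_{\overline k})\rtimes\operatorname{Gal}(\overline k/k').
\]
Schur's lemma gives a homomorphism $\operatorname{Gal}(\overline k/k')\to PGL_r(\Q_\ell)$, where $r$ is the rank of $\cL$. It is continuous, because the monodromy of $\cL$ spans the matrix algebra. A small open subgroup of $PGL_r(\Q_\ell)$ lifts to $SL_r(\Q_\ell)$. Therefore $\cL$, and with it $\cK_\gamma$, descends to a finite Galois extension of $k$, which we again call $k'$.

\textbf{Step 4. Descent to $k$.} Restrict $\cK_\gamma$ to the $t$-line over $s=x=y=0$, and take its geometric cohomology relative to the point $t=1$. This operation kills negligible complexes. So it produces a line $L$, with an action of $\operatorname{Gal}(\overline k/k')$. Twist $\cK_\gamma$ so that this action is trivial, and fix a basis vector of $L$.

For each conjugate of $\cK_\gamma$ under $\operatorname{Gal}(k'/k)$, there is exactly one geometric isomorphism with $\cK_\gamma$ which matches the basis vectors. Being unique, these isomorphisms are defined over $k'$ and satisfy the cocycle condition. Hence $\cL$ and $\cK_\gamma$ descend to $k$, with trivial Galois action on $L$.

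The only non-negligible constituent of $\cK_\gamma|_{s=0}$ is a twist of $\cI$ by a Galois character, and that character is $L$. So $\cK_\gamma|_{s=0}\approx\cI$ over $k$.

\subsection{Proof of Proposition \ref{model}}

We keep the notation $Z,\cL$ of \ref{kernel_proof}.

\textbf{Step 1. The local system extends} (compare \cite{P}). Choose a lattice in $\cL$, and a finite \'etale cover $Z'\to Z$ which trivializes it modulo $\ell^2$. Spread $Z'\to Z$ out over a regular $B$. We show that, after shrinking $B$, the kernel $N$ of the surjection $\pi_1(Z_k)\to\pi_1(Z_B)$ acts trivially on $\cL$.

The group $N$ is unchanged when we pass to a connected finite \'etale cover of $Z_B$. So we may assume that $Z'_B$ has geometrically connected fibers and a section, and is the complement of a relative normal crossings divisor in a smooth proper $B$-scheme. By the homotopy sequence \cite[XIII, \S4]{SGA1}, the group $N\cap\pi_1(Z_{\overline k})$ dies in the maximal pro-$\ell$ quotient of $\pi_1(Z'_{\overline k})$. It therefore acts trivially on $\cL$.

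It follows that the action of $N$ commutes with the geometric monodromy. So $N$ acts by scalars, which lie in the torsion free group $1+\ell^2\Z_\ell$. By purity of the branch locus, $N$ is topologically generated by inertia groups of divisors. These act quasi-unipotently by Grothendieck's monodromy theorem, and hence trivially.

\textbf{Step 2. Property (b).} The perverse extensions of $\cL$ and of its dual are obtained by finitely many direct images and truncations \cite[2.1.11]{BBD}. We perform these operations over $B$. By Deligne's generic base change theorem (see \cite[\S6.1]{BBD}), they commute with passage to the fibers after shrinking $B$. By Pink's theorem \cite[Theorem 8.18.2]{K1}, after a further shrinking the geometric monodromy group of $\cL$ is the same on all fibers.

\textbf{Step 3. Property (a).} Put $T=\Spec(B\otimes\Q)$. Choose a Whitney stratification of the total space over $T$, defined over $\Q$ and adapted to $\cK_\gamma$. Shrink $B$ so that the strata are smooth over $T$.

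Every complex fiber is then transverse to the strata. So the microsupport of a fiber of $\cK_\gamma$ is the closure of the fiber of a fixed union of relative conormal bundles, namely those of the strata with non-zero normal Morse group. These bundles are smooth over $T$. Their part with $\tau\neq0$ lies in $\Lambda_\gamma$ over the generic point of $T$, and hence everywhere.

Thus the fiber in (a) has class in $A_{\gamma'}$. After shrinking $B$, this class equals $1$ at $s=0$, by Lemma \ref{special}. So it is $a_{\gamma'}$.

\subsection{Proof of Lemma \ref{special}}

Let $c$ be the difference of the two classes in the Grothendieck group over $B$, and let $i$ be the section $t=0$. By assumption, $c'=c-\pi^*i^*c$ vanishes over $k$.

Choose normal connected strata on which $c'$ is a virtual local system, and shrink $B$ so that all of them dominate $\Spec B$. The Galois group of the function field of a stratum surjects onto its fundamental group. Hence $c'$ vanishes on every stratum. So $c=\pi^*i^*c$ over $B$, and both claims follow, since $\sum_t\psi(t)=0$.

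\subsection{Proof of Proposition \ref{ends}}

\textbf{Step 1. Point transformations.} Let $\gamma(s)=g_{\varphi_s,f_s}$ be a path. Then $\Lambda_\gamma$ is the part $\tau\neq0$ of the conormal bundle of $\{x=\varphi_s(y),\ t=f_s(y)\}$. So $a_\gamma$ is the class of the constant sheaf on this subvariety, and
\[
\rho(\gamma)\,\delta_y=\psi(f_1(y))\,\delta_{\varphi_1(y)}.
\]
In particular, $\rho(\gamma)=W(\gamma(1))$ for paths in $H(V)$ and for paths of shears.

\textbf{Step 2. Linear maps.} The constant sheaf on $\{t=xy\}$ gives an element of $A_w$. The $n$-th Tate twist of the constant sheaf on $\{t=-xy\}$ gives an element of $A_{w^{-1}}$. They are inverse to each other, because their product is constant in $t$ off the diagonal and equals $1$ on it.

The group $Sp(V)(k)$ is generated by $w$ and the shears. Hence each $c\in Sp(V)(k)$ admits a unit $e_c\in A_c$, with inverse in $A_{c^{-1}}$, whose operator is a scalar multiple of $W(c)$. If $\gamma$ is a path of shears, uniqueness gives $a_{c\gamma c^{-1}}=e_ca_\gamma e_c^{-1}$. Therefore $\rho(c\gamma c^{-1})=W(c\gamma(1)c^{-1})$.

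Since $k[s]$ is Euclidean, $Sp(V)(k[s])$ is also generated by $w$ and the shears. So every path $l$ in $Sp(V)$ is a product of paths $c\gamma c^{-1}$ as above, and $\rho(l)=W(l(1))$.

\textbf{Step 3. Loops.} Let $\gamma$ be a path with $\gamma(1)=1$. Write $\gamma=hlu$ over $k[s]$, as in Lemma \ref{paths}. Each factor is a path with end $1$. By Steps 1 and 2, $\rho(\gamma)=\rho(u)$.

Let $a$ be the canonical class of the family $u(s)_r$ on the $(s,r)$-plane. This family is trivial on the lines $s=0$, $r=0$ and $s=1$. By Lemma \ref{estimate} and (\ref{constant}), $a=1$ on these three lines. The restriction of $a$ to $r=1$ is therefore $a_u$, and it equals $1$ at $s=1$. So $\rho(\gamma)=1$. Hence $\rho$ descends to a homomorphism on the group of ends of paths, which is all of $G_n(k)$.

\textbf{Step 4. Formula (\ref{point}).} Write $g_{\varphi,f}=g_{A,0}\,g_{\varphi',f}$, where $A=d\varphi_0$. The first factor lies in $Sp(V)$. The second is the end of the path of point transformations given by
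\[
\varphi_s(x)=s\varphi'(0)+s^{-1}\big(\varphi'(sx)-\varphi'(0)\big),\qquad f_s=sf.
\]
Now apply Steps 1 and 2.

\subsection{Proof of Proposition \ref{unitary}}

Let $g$ be the end of a path $\gamma$. Let $\cK^\dagger$ be the pull-back of the Verdier dual $\D\cK_\gamma$ under $(s,x,y,t)\mapsto(s,y,x,-t)$. Then $ss(\cK^\dagger)=\Lambda_{\gamma^{-1}}$. By (\ref{constant}) and Lemma \ref{special}, after shrinking $B$ the product
\[
\Op_{b,s}(\cK^\dagger)\,\Op_{b,s}(\cK_\gamma)
\]
is independent of $s$.

By Proposition \ref{model}(b), the fiber of $\cK_\gamma$ at $b$ is an irreducible perverse sheaf up to shift. It is therefore $\iota$-pure, by Lafforgue's theorem \cite[\S VII]{L}; see also \cite{Z}. For a pure perverse sheaf, the trace function of the dual is a positive constant times the complex conjugate trace function \cite[Lemma 1.8.1]{K2}.

Hence $\Op_{b,s}(\cK^\dagger)$ is a non-zero multiple, independent of $s$, of $\Op_{b,s}(\cK_\gamma)^*$. So $\Op_{b,s}(\cK_\gamma)^*\Op_{b,s}(\cK_\gamma)$ is independent of $s$. At $s=0$ it is the identity.

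\subsection{Proof of Proposition \ref{independent}}

Let $(\ell,\iota)$ and $(\ell',\iota')$ be two choices, giving $\rho$ and $\rho'$. Let $g$ be the end of a path $\gamma$. Denote by $\cK$ the $\ell$-adic kernel of $\gamma$, and by $\cK'$ and $\cN'$ the $\ell'$-adic kernels of $\gamma$ and $\gamma^{-1}$.

\textbf{Step 1. The choice of $B$.} The characteristic cycles of $\cK$ and $\cK'$ agree up to sign on $\{\tau\neq0\}$. Their other components are conormal to subvarieties invariant under translation of $t$. By (M6), their rank functions agree up to sign, modulo functions independent of $t$. Restriction to $s=0$ shows that the sign is $+$. Also, by Lemmas \ref{estimate} and \ref{rigid}, the complexes $(\cK'\ast\cN')^\circ$ and $(\cN'\ast\cK')^\circ$ have the same cohomology sheaves as $\cI^\circ$.

Choose $B$ so that these two statements persist over $B$, Proposition \ref{model} holds for the three kernels, and their operators at $s=0$ are the identity. Arrange also that $\cK$ and $\cK'$ have lisse cohomology on strata which are complements of relative normal crossings divisors in smooth proper $B$-schemes. By Abhyankar's lemma, these local systems are tame on every fiber. Note that $B$ does not depend on $\iota$ or $\iota'$.

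Fix $b:B\to\Fq$ and $\psi$. From now on we work on the fiber at $b$.

\textbf{Step 2. A companion.} By the theorems of Lafforgue, Drinfeld and Gabber \cite{L,Dr,F} (see \cite{Z}), there is a geometrically irreducible shifted perverse Weil $\overline\Q_{\ell'}$-sheaf $\cQ$ with the same complex trace functions as $\cK$, over all extensions of $\Fq$.

On each stratum, the class of $\cQ$ is a combination of companions of tame local systems. These companions are tame. Indeed, tameness can be tested on curves \cite{KeS}. On a curve it is detected by the rank and the Euler characteristic, and these are determined by the traces.

\textbf{Step 3. Irreducibility.} Let a hat denote the Fourier--Deligne transform in $t$, without shift, restricted to $\tau\neq0$. It kills negligible kernels, preserves purity, and takes non-negligible irreducible perverse sheaves to shifted irreducible ones. It turns $\ast$ into the composition of complexes on $T\times X\times X$ over $T=\A^1\times\mathbb G_m$. The unit of this composition is the constant sheaf on $T\times\Delta$, where $\Delta$ is the diagonal.

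By Step 1, the functor $\Psi(F)=F\circ\widehat{\cN}'$ is an equivalence, with inverse $F\mapsto F\circ\widehat{\cK}'$. So $\Psi$ is also the right adjoint of the latter functor:
\[
\Psi(F)\simeq\D\big(\D F\circ{}^t\widehat{\cK}'\big),
\]
where ${}^t$ exchanges the two copies of $X$.

Let $e$ be the weight of $\widehat{\cK}'$. Taking $F$ to be the unit shows that $\widehat{\cN}'$ has weight $-e$. Now let $F$ be pure of weight $a$. By Deligne's theorem \cite{D}, the first description of $\Psi(F)$ gives weights $\leq a-e$, and the second gives weights $\geq a-e$. Hence
\[
\cM=\widehat{\cQ}\circ\widehat{\cN}'
\]
is pure. Its geometric endomorphisms are scalars, because $\Psi$ is an equivalence. By the decomposition theorem, $\cM$ is a geometrically irreducible shifted perverse sheaf.

\textbf{Step 4. Euler characteristics.} We use the following consequence of a theorem of Deligne \cite[\S2]{I}. Let $\mathcal F$ be a local system on $Z$, tame along a normal crossings compactification. For any morphism $f:Y\to Z$ and any complex $\mathcal G$ on $Y$,
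\[
\chi_c(Y,f^*\mathcal F\otimes\mathcal G)=\operatorname{rank}(\mathcal F)\,\chi_c(Y,\mathcal G).
\]
Indeed, on a compactification of $Y$ which maps to that of $Z$, wild inertia acts trivially on $f^*\mathcal F$.

It follows that, for a subvariety $Y\subset T\times X\times X$, the number $\chi_c(Y,\cM)$ depends on $\cQ$ only through its rank function. A rank function independent of $t$ is that of a negligible kernel, and contributes zero. By Step 1 we may thus replace $\cQ$ by $\cK'$, and we obtain
\begin{equation}\label{euler}
\chi_c(Y,\cM)=\chi_c\big(Y\cap(T\times\Delta)\big).
\end{equation}

\textbf{Step 5. Conclusion.} Apply (\ref{euler}) to points. By Step 3, $\cM$ is, up to shift, the perverse extension of a rank one local system on a dense open subset of $T\times\Delta$. This local system is unramified along every divisor, for otherwise $\cM$ would vanish at the general point of that divisor. So it is lisse on $T\times\Delta$.

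Now apply (\ref{euler}) to a line in the direction of $s$. The Swan conductor at infinity is zero, so $\cM$ is geometrically constant on the line. Thus the trace function of $\cM$ is independent of $s$. At $\tau=1$, it is the identity matrix for $s=0$, and $\rho(g)\rho'(g)^{-1}$ for $s=1$. Hence $\rho(g)=\rho'(g)$.

Taking $\ell'=\ell$ and $\iota'=\nu\circ\iota$ gives the second claim.

\subsection{Proofs of Propositions \ref{product}, \ref{duality} and \ref{reduction}}

By the principle of Subsection \ref{uniform}, it suffices to prove the identities for germs.

\subsubsection{Products and duality}
The external product of $\cK_\gamma$ with the constant sheaf on the diagonal of $\A^{n'}$ has class $a_{\gamma\times1}$, by uniqueness. So $\rho(g\times1)=\rho(g)\otimes1$, and similarly for $1\times g'$.

The pull-back of $\cK_\gamma$ under $t\mapsto-t$ has class $a_{\overline\gamma}$. So $\rho_\psi(\overline g)=\rho_{\overline\psi}(g)$. By Proposition \ref{independent}, this is the complex conjugate of $\rho_\psi(g)$.

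\subsubsection{Reduction}
In characteristic zero, every transformation preserving $N$ induces one of $C_{n''}$, because $\alpha|_N=pr^*\alpha$ determines the fibers of $pr$. If $g=hlu$ preserves $N$, then so do $h$, $l$, and the path $\gamma=(u_r)$. For $h$ and $l$, the formula is a classical property of $W$ \cite[Theorem 2.4]{Ge}. Since $j(u_r)$ is a unit of $k[r]$, we have $j(u)=1$.

Let $F$ be the restriction of $\cK_\gamma$ to $y'=0$. Apply (M2), using the coordinates $(s,x,\xi,\tau)$ on $\Lambda_\gamma$. We find that every point of $ss(F)$ is the restriction of a point of $\Lambda_\gamma$ with $y'=0$. At such a point $x'=0$, $(x'',\xi'',t)=\gamma''(s)(y'',\eta'',0)$, and $\beta_\gamma=\beta_{\gamma''}$.

Therefore $F^\circ$ is supported on $x'=0$, and there its class lies in $A_{\gamma''}$. This class equals $1$ at $s=0$, so it is $a_{\gamma''}$. This gives the formula for $u$.

\subsection{Proof of Proposition \ref{atlas}}

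For $u=s(x)h$ we have
\[
f(u^{-1}du)=(\operatorname{Ad}^*_hf)(s^{-1}ds)+d\chi(h).
\]
So (\ref{chart}) respects the forms. The orbit map $P/U_f\to f+\mathfrak p^\perp$ is an isomorphism, being a closed immersion between varieties of the same dimension. Also, $s^{-1}ds$ identifies the tangent spaces of $X$ with $\mathfrak u/\mathfrak p$. Hence (\ref{chart}) is an isomorphism. It commutes with translations of $t$.

In Malcev coordinates on $C_f$, the Campbell--Hausdorff formula bounds the degrees of the charts, and of the action of $U$, in terms of $m$. The inverse of an automorphism of $\A^N$ of degree $e$ has degree at most $e^{N-1}$ \cite{BCW}. This bounds the degree of the atlas.

For $u\in U(\Fq)$ write $u\,s(x)=s(\varphi_u(x))\,h_u(x)$, with $h_u(x)\in P$. In the chart (\ref{chart}), $u$ acts by the point transformation $g_{\varphi_u,\,\chi\circ h_u}$. Its Jacobian is $1$, because $U(\Fq)$ is a $p$-group. By (\ref{point}), $u$ sends $\delta_y$ to $\psi(\chi(h_u(y)))\,\delta_{\varphi_u(y)}$. This is the induced representation, written in the basis given by the coset representatives $s(y)$.

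\end{document}
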